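# Universality for Markov processes on partitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borodin and Olshanski constructed Markov processes on partitions with determinantal dynamical correlations and computed their scaling limits. We determine these limits for a wide class of reversible jump rates, including the Metropolis and heat bath rules, with no solvability or gradient condition. For the poissonized Plancherel measure, the longest rows converge to the Airy line ensemble. The fluctuations of the whole diagram converge to an Ornstein–Uhlenbeck process governed by a half-Laplacian, in which the rates survive only through one function given by a variational formula. For the z-measures we prove universality of the extended Whittaker kernel. The main step is a description of the closed forms of the discrete sine process.

## Introduction

Random partitions of representation theoretic origin behave in many ways like spectra of random matrices. In [BO1], [BO2], Borodin and Olshanski carried this analogy over to dynamics. They built reversible jump processes for the z-measures and for the poissonized Plancherel measure, proved that these processes are determinantal, and obtained the extended Whittaker, gamma, sine and Airy kernels as limits.

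All of this rests on one particular choice of jump rates. For other choices, such as the Metropolis rule, no formulas are available. One may therefore ask whether the limits belong to the measures or only to that choice. We show that at the edges the limits do not depend on the rates. In the bulk the time scale and the Gaussian character of the limit persist, and the rates enter through a single function of the local slope.

We now state the results. Let $\mathbb Y$ be the set of Young diagrams, and let
$$M(\lambda)=e^{-L^2}L^{2|\lambda|}\left(\frac{\dim\lambda}{|\lambda|!}\right)^2,\qquad L\to\infty,$$
be the poissonized Plancherel measure. We encode $\lambda$ by the indicator $\eta$ of the set $\{\lambda_i-i+\frac12\}\subset\mathbb Z'=\mathbb Z+\frac12$. An *edge* $e=(\lambda,\nu)$ is a pair of diagrams in which $\nu$ is $\lambda$ with one more box. If this box has content $x=x(e)$, a particle crosses the *bond* $x$, from $x-\frac12$ to $x+\frac12$. Put
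$$r(e)=\sqrt{M(\nu)/M(\lambda)}.$$

Every $M$-reversible process that moves along edges has rates
$$\lambda\to\nu:\ a(e)r(e),\qquad\qquad \nu\to\lambda:\ a(e)/r(e)$$
for some function $a$. The choice $a\equiv1$ gives the process of [BO2], slowed down $L$ times. We call it the *solvable process*. We say that the rates are *regular* if
$$a(e)=A\bigl((\eta_{x(e)+y})_{y\in W},\,r(e)\bigr),$$
where $W\subset\mathbb Z'\setminus\{\pm\frac12\}$ is finite, and $A>0$ is independent of $L$, continuous in $r$, and satisfies
$$A(\pi,r)\le C\,(r/r'+r'/r)^C A(\pi',r')\quad\text{for all }\pi,\pi',r,r'. \tag{0.1}$$
The Metropolis rule is $A=\min(r,1/r)$, and the heat bath rule is $A=(r+1/r)^{-1}$. Both are regular. We write $\lambda(t)$ for the stationary process.

For $u\in(-2,2)$ let $\mathbb S_u$ be the discrete sine process on $\mathbb Z'$ with density $\frac1\pi\arccos\frac u2$. Under $\mathbb S_u$ the ratio $r$ at the bond $0$ is replaced by
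$$r_0=\exp\sum_{d=\frac32,\frac52,\dots}q(d)(\eta_{-d}-\eta_d),\qquad q(d)=\log\frac{d+1/2}{d-1/2}. \tag{0.2}$$
Let $\mu_u$ be the probability measure proportional to $\eta_{-1/2}(1-\eta_{1/2})\,r_0\,\mathbb S_u$. A function $w(\eta)$ is *local* if it depends on finitely many sites. Let $\partial w$ be the change of the formal sum of all translates of $w$ when a particle moves from $-\frac12$ to $\frac12$. Define
$$\kappa(u)=\inf_{w\text{ local}}\int a\,(1+\partial w)^2\,d\mu_u. \tag{0.3}$$

Let $\sigma(du)=\frac1{2\pi}\sqrt{4-u^2}\,du$, and let $(\cdot,\cdot)$ be the inner product of $L^2(\sigma)$. The polynomials $f_k(2\cos\varphi)=\sin k\varphi/\sin\varphi$, $k\ge1$, form an orthonormal basis. Define the operator $\Lambda$ by $\Lambda f_k=kf_k$. With $c(\square)$ the content of a box, set
$$Y_f(\lambda)=\frac1L\sum_{\square\in\lambda}f\Bigl(\frac{c(\square)}L\Bigr)-\mathbb E\,\frac1L\sum_{\square\in\lambda}f\Bigl(\frac{c(\square)}L\Bigr).$$

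**Theorem A.** *For any regular rates, $\kappa$ is bounded away from $0$ and $\infty$. As $L\to\infty$, the variables $Y_f(\lambda(Lt))$, indexed by polynomials $f$ and times $t$, converge in finite-dimensional distributions to a centered Gaussian family. The covariance of the limits indexed by $(f,s)$ and $(g,t)$ is*
$$\bigl(f,\ \Lambda^{-1}e^{-|t-s|\Lambda\kappa}\,g\bigr).$$

In other words, the centered length $h$ of the diagonal of content $2L\cos\varphi$ satisfies in the limit
$$\partial_th=-\kappa\,(-\partial_\varphi^2)^{1/2}h+\sqrt{\kappa/\pi}\;\Xi,$$
with Dirichlet conditions on $(0,\pi)$ and space-time white noise $\Xi$. At a fixed time this is the poissonized form of Kerov's central limit theorem [IO]. For the solvable process $\kappa\equiv1$, and $h$ is the Gaussian free field in a strip. For the Metropolis rule $\kappa$ is not constant (§5.1), so its bulk limit is not a time change of the solvable one.

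At the edge this dependence on the rates disappears. Put $a_+=A((0,\dots,0),1)$.

**Theorem B.** *For any regular rates, the processes*
$$t\mapsto L^{-1/3}\bigl(\lambda_i(L^{2/3}t/a_+)-2L\bigr),\qquad i=1,2,\dots,$$
*converge jointly, in finite-dimensional distributions, to the stationary Airy line ensemble.*

Now let $M$ be the z-measure $M_{z,z',\xi}$ of [BO1], with $(z,z')$ fixed in the principal or complementary series, and define $r(e)$ as before. Let $A(r)>0$ be continuous, with $A(1)=1$ and $A+1/A\le C(r+1/r)$.

**Theorem C.** *In the stationary process of [BO1], multiply both rates along each edge $e$ by $A(r(e))$. As $\xi\to1$, the row and column lengths multiplied by $1-\xi$ have the same limiting finite-dimensional distributions as for $A\equiv1$. Thus the limit is described by the extended Whittaker kernel.*

Dynamics with general rates have been constructed for several determinantal measures, see [CY], [LO]. The half-Laplacian appears in Spohn's study of Dyson's model [Sp]. For diffusions of log-gases, dynamical universality with respect to the equilibrium measure is proved in [KO]. In [HZ], [HXX], edge limits are obtained from a characterization of the Airy$_\beta$ line ensemble by the evolution of its Stieltjes transform. We know of no earlier scaling limit for a lattice log-gas with general reversible rates.

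Formula (0.3), and the plan of proving it by classifying closed forms, come from Varadhan's non-gradient method [V]. See [F] for fluctuations and [VY] for Gibbs measures with a mixing condition. These results do not apply here. The interaction is logarithmic, the correlations decay slowly, and for the Metropolis rule $a$ is not bounded below.

We overcome this in two steps. First, a Bochner inequality for the solvable process shows that the potential of a closed form of mean zero is sublinear. Second, the small variance of smooth statistics of the sine process lets us localize that potential.

Several other ideas are borrowed. Discrete Bochner identities appear in [BCDP], and ours produces the kernel $(x-y)^{-2}$ familiar from [EY]. The block averaging in §4.2 resembles the multiscale Poincaré inequality [AKM]. Section 5 uses two-scale limits as in [ZP] and the resolvent method of [KV]. Theorems B and C rest on an energy comparison with the solvable process, in the spirit of [QS].

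All our results concern equilibrium and finite-dimensional distributions. We have no closed formula for $\kappa$.

Section 1 collects general facts about the processes, and Section 2 contains estimates for the Plancherel measure. The Bochner inequality is proved in Section 3 and the theorem on closed forms in Section 4. Theorems A, B and C are proved in Sections 5, 6 and 7.

## 1. One-box processes

### 1.1. Dirichlet forms

Let $M$ be a strictly positive probability measure on $\mathbb Y$. Let $m,a$ be positive functions on edges with $\sum m<\infty$ and $\sum ma<\infty$. Consider the process that leaves $\lambda$ along an incident edge $e$ at rate $m(e)a(e)/M(\lambda)$. Its jump chain is positive recurrent, so it does not explode.

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(M)$. The generator is $\mathcal L$, the semigroup is $P_t$, and the Dirichlet form is
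$$\mathcal E(f,g)=\sum_e m\,a\,\nabla f\,\nabla g,\qquad \nabla f(\lambda,\nu)=f(\nu)-f(\lambda).$$
A superscript $0$ refers to $a\equiv1$. Every $f\in L^2(M)$ with $\mathcal E(f):=\mathcal E(f,f)<\infty$ is a limit of finitely supported functions in the form norm. To see this, truncate first the values and then the support, and use dominated convergence.

**Lemma 1.1.** *Put $\hat a=(1-a)^2/a$. For bounded $f$,*
$$\|P_tf-P^0_tf\|^2\le\frac12\int_0^t\sum_e m\,\hat a\,(\nabla P_s^0f)^2\,ds.$$

*Proof.* Let $g=P_sf-P_s^0f$. All functions involved are bounded, so they lie in both form domains. Hence
$$\tfrac12\tfrac d{ds}\|g\|^2=-\sum ma(\nabla g)^2+\sum m(1-a)\,\nabla P^0_sf\,\nabla g\le\tfrac14\sum m\hat a(\nabla P_s^0f)^2.\qquad\square$$

Let $t_1<\dots<t_n$, $s_j=t_{j+1}-t_j$ and $|F_j|\le1$. By telescoping, the values of $\mathbb E\prod F_j(\lambda(t_j))$ for the two processes differ by at most
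$$\sum_{j<n}\|(P_{s_j}-P^0_{s_j})g_j\|,\qquad g_{n-1}=F_n,\quad g_{j-1}=F_j\,P^0_{s_j}g_j. \tag{1.1}$$

### 1.2. The solvable process

Until §7, $M$ is the poissonized Plancherel measure, $\Omega=\sqrt M$, and $m(\lambda,\nu)=\Omega(\lambda)\Omega(\nu)$. The finiteness of $\sum ma$ will follow from (2.4).

Let $\eta^x$ be $\eta$ with the sites $x\pm\frac12$ exchanged. Let $\mathcal C_x^+$ and $\mathcal C_x^-$ be the events that $(\eta_{x-1/2},\eta_{x+1/2})$ equals $(1,0)$ and $(0,1)$. By the hook formula, $r(e)=r_{x(e)}$, where
$$\log r_x=\log L-\sum_{d\ge3/2}q(d)\,(\eta_{x+d}+1-\eta_{x-d}). \tag{1.2}$$
This defines $r_x$, and hence $a_x$, for every diagram. Neither depends on the sites $x\pm\frac12$. Put
$$R_x=r_x+r_x^{-1},\qquad c_x^+=1_{\mathcal C_x^+}\,r_x,\qquad c_x^-=1_{\mathcal C_x^-}\,r_x^{-1}.$$

The $c^\pm_x$ are the rates of the solvable process. Since the transition and cotransition probabilities of the Young graph sum to $1$,
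$$\sum_xc_x^+=L,\qquad \sum_xc_x^-=|\lambda|/L. \tag{1.3}$$
In particular, $\mu_L=m/L$ is a probability measure on edges. From (1.2),
$$r_y(\eta^x)=\frac{(x-y)^2}{(x-y)^2-1}\,r_y(\eta),\qquad \eta\in\mathcal C_x^+,\ |x-y|\ge2. \tag{1.4}$$

**Lemma 1.2.** *If $f,G\in L^2(M)$ and $|\nabla f|\le\nabla G$, then $|\nabla P^0_tf|\le\nabla P^0_tG$.*

*Proof.* Suppose that $\lambda\subset\lambda'$ and that the same box, of content $y$, can be added to both. The boxes of $\lambda'/\lambda$ have contents at distance at least $2$ from $y$, so $r_y(\lambda')\ge r_y(\lambda)$ by (1.4). Thus the larger diagram gains a given box faster and loses it more slowly. The basic coupling therefore preserves inclusion, and $P_t^0$ preserves increasing functions. Apply this to $G\pm f$. $\square$

The proof uses only (1.4). It remains valid if the rates at each bond are multiplied by a nonnegative constant depending on the bond.

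## 2. Estimates for the Plancherel measure

### 2.1. Determinantal measures

Let $\eta$ be determinantal with a real symmetric kernel $0\le K\le1$. For real $f\in\ell^2$ put $X_f=\sum f(y)(\eta_y-\mathbb E\eta_y)$.

**Lemma 2.1.** *(i) $\mathbb Ee^{X_f}\le\exp(\frac14\sum f(y)^2)$.*

*(ii) Conditioning on the value at one site gives a process of the same kind on the other sites. Its density changes by at most $1$ in $\ell^1$, and decreases if the value is $1$.*

*(iii) If $K$ is a projection, then $\|X_f\|_p\le C_p(\sup|f|+\|X_f\|_2)$ for all $p<\infty$.*

*Proof.* We may assume that $f$ is finitely supported.

(i) If $f$ has one sign, Hadamard's inequality gives
$$\det(1+(e^f-1)K)\le\prod_y\bigl(1+(e^{f(y)}-1)K(y,y)\bigr).$$
Apply Hoeffding's lemma, and combine the two signs by Cauchy–Schwarz.

(ii) Conditioning on a particle at $y$ subtracts $K(\cdot,y)K(y,\cdot)/K(y,y)$ from the kernel [Ly], and $K^2\le K$. For a hole, use $1-K$.

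(iii) Compare [BD]. The law tilted by $e^{tX_f}$ is determinantal, and its kernel is the projection $K_t$ onto $e^{tf/2}\operatorname{Ran}K$, see [Bu]. The tilted variance of $X_f$ is the squared Hilbert–Schmidt norm of
$$(1-K_t)fK_t=(1-K_t)e^{tf/2}\,(1-K)fK\,e^{-tf/2}K_t.$$
Thus $\frac{d^2}{dt^2}\log\mathbb Ee^{tX_f}\le e^{2|t|\sup|f|}\|X_f\|_2^2$. Take $|t|=(\sup|f|+\|X_f\|_2)^{-1}$. $\square$

### 2.2. The ratios $r_x$

Write $J_k=J_k(2L)$. By [BO2, Theorem 3.3], the solvable process $\lambda(Lt)$ is determinantal with kernel
$$\pm\sum_{j=\frac12,\frac32,\dots}e^{-j|s-t|}J_{y\pm j}J_{y'\pm j}, \tag{2.1}$$
where the upper sign is taken for $s\ge t$. If $x/L\to u\in(-2,2)$, the configuration seen from $x$ converges to $\mathbb S_u$ [BOO]. The measure $\mathbb S_u$ is ergodic under shifts [So].

Put $\varsigma(s)=2\sinh(s/2)$. The generating function of the Bessel functions gives
$$\sum_ne^{sn}J_nJ_{n+k}=e^{-sk/2}I_k(2L\varsigma(s)). \tag{2.2}$$
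Let $S$ be a random integer with $\mathbb P(S=n)=J_n^2$. By (2.1), $\mathbb E\eta_y=\mathbb P(S>y)$.

**Proposition 2.2.** *(i) $\mathbb ER_x^p$ and $\mathbb E[R_x^p\mid\mathcal C_x^+]$ are at most $C_p(1+|x|/L)^p$.*

*(ii) If $x/L\to u\in(-2,2)$, the convergence to $\mathbb S_u$ holds jointly with the convergence of the $r_{x+y}$ to the translates $r_y$ of (0.2).*

*(iii) If $x/L\to2$, then, given $\mathcal C_x^+$, we have $r_x\to1$ and $a_x\to a_+$ in probability.*

*Proof.* Let $f(\pm d)=\mp q(d)$ for $d\ge\frac32$, and $f(\pm\frac12)=0$. The expectation of the sum in (1.2) telescopes, which gives
$$\log r_x=\beta_x+X_{f(\cdot-x)},\qquad \beta_x=-\mathbb E\log\frac{\max(|S-x|,1)}L .$$

By (2.2), $\mathbb Ee^{itS}=J_0(4L\sin\frac t2)$. Hence $S/L$ converges, with all moments, to the arcsine law on $[-2,2]$. Esseen's concentration inequality and $|J_0(t)|\le C|t|^{-1/2}$ give
$$\mathbb P(|S-x|\le n)\le C\sqrt{n/L},\qquad n\ge1.$$
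So the logarithm is uniformly integrable, and $|\beta_x|\le C+\log(1+|x|/L)$. The logarithmic potential of the arcsine law vanishes on $[-2,2]$. Therefore $\beta_x\to0$ when $x/L\to u\in[-2,2]$.

Now (i) follows from Lemma 2.1(i),(ii).

The part of $X_{f(\cdot-x)}$ coming from distances greater than $j$ is sub-Gaussian with variance parameter $O(1/j)$. This holds for every $L$ and also for $\mathbb S_u$. It proves the almost sure convergence of (0.2), and it proves (ii).

For (iii), condition on $\eta_{x-1/2}=1$. The same tail has conditional mean and variance $O(1/j)$. At any other fixed displacement from $x$, the conditional density is at most the unconditional one, which tends to $0$. So $\mathcal C_x^+$ has conditional probability tending to $1$, the nearby sites are empty, and $\log r_x\to0$. $\square$

Put $\tilde x=L^{-1/3}(x-2L)$. Suppose that $s=\varepsilon L^{-1/3}$ with $\frac12L^{-2/3}\le\varepsilon\le6$. By (2.2) and $I_0(t)\le Ct^{-1/2}e^t$,
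$$\sum_x\mathbb P(S\ge x)e^{\varepsilon\tilde x}=\frac{e^{-2Ls}I_0(2L\varsigma(s))}{1-e^{-s}}\le C\varepsilon^{-3/2}. \tag{2.3}$$
We also have $\sum_{x(e)=x}m(e)R_x^p=\mathbb Ec_x^+R_x^p$ and $\mathbb P(\mathcal C_x^+)\le\mathbb P(S\ge|x|)$. Together with Proposition 2.2(i), this gives
$$\int(R+|x|/L)^p\,d\mu_L\le C_p,\qquad \sum_em\,R^pe^{\varepsilon\tilde x}\le C_p\,\varepsilon^{-3/2}\quad(L^{-2/3}\le\varepsilon\le4). \tag{2.4}$$
For the second bound, dominate the powers of $1+|x|/L$ by $C_p\cosh(\varepsilon\tilde x/2)$ and use (2.3). Note that $a^{\pm1}\le CR^C$ by (0.1).

Call $F$ *quasilocal* if it is a continuous function of finitely many $\eta_y$ and $r_y$, bounded by a polynomial in the corresponding $R_y$. Write $F_x$ for its translate to $x$. By Proposition 2.2, $\mathbb EF_x\to\mathbb E_uF$ whenever $x/L\to u\in(-2,2)$, where $\mathbb E_u$ refers to $\mathbb S_u$. In particular, $\mathbb E_uF$ is continuous in $u$. Moreover, for $\zeta\in C_c(-2,2)$,
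$$\frac1L\sum_x\zeta(x/L)F_x\to\int\zeta(u)\,\mathbb E_uF\,du\quad\text{in }L^2(M). \tag{2.5}$$
To prove this, replace $F$ by the average of $j$ consecutive translates, let $L\to\infty$, and then let $j\to\infty$ using ergodicity.

Detailed balance also passes to the limit:
$$\mathbb E_u\bigl[1_{\mathcal C_x^+}r_x^2F(\eta^x)\bigr]=\mathbb E_u\bigl[1_{\mathcal C_x^-}F\bigr]. \tag{2.6}$$
This holds for local $F$, and hence for all measurable $F\ge0$. The exchange $\eta\mapsto\eta^x$ multiplies each $r_y$ by a local function, which is the same for $M$ and for $\mathbb S_u$. In particular, (1.4) holds for $\mathbb S_u$.

### 2.3. Linear statistics

Let $G_s(\lambda)=\sum_{\square\in\lambda}e^{sc(\square)}$.

**Proposition 2.3.** *For $t\ge0$, we have $\operatorname{Cov}(G_s,P^0_{Lt}G_{s'})=\sum_{k\ge1}e^{-kt}\gamma_k(s,s')$, where*
$$\gamma_k(s,s')=\frac{I_k(2L\varsigma(s))}{\varsigma(s)}\,\frac{I_k(2L\varsigma(s'))}{\varsigma(s')}\,\frac{\varsigma(k(s+s'))}{\varsigma(s+s')}.$$

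*Proof.* By (2.1),
$$\operatorname{Cov}(\eta_y,P^0_{Lt}\eta_{y'})=\sum_{i,j=\frac12,\frac32,\dots}e^{-(i+j)t}J_{y+i}J_{y-j}J_{y'+i}J_{y'-j}. \tag{2.7}$$
Also $G_s-\mathbb EG_s=\varsigma(s)^{-1}\sum_ye^{sy}(\eta_y-\mathbb E\eta_y)$. By (2.2),
$$\sum_ye^{sy}J_{y+i}J_{y-j}=e^{s(j-i)/2}I_{i+j}(2L\varsigma(s)).$$
It remains to sum a geometric progression over $i+j=k$. $\square$

**Corollary 2.4.** *(i) For polynomials $f$, $\|L\mathcal L^0Y_f+Y_{\Lambda f}\|\to0$.*

*(ii) The law of $x/L$ under $\mu_L$ converges to $\sigma$, with all moments.*

*(iii) For continuous $f,g$ of polynomial growth, $\langle Y_f,Y_g\rangle\to(f,\Lambda^{-1}g)$.*

*Proof.* We have $e^{\alpha u}=\sum_kk\alpha^{-1}I_k(2\alpha)f_k(u)$. Hence
$$L^{-2}\gamma_k(\alpha/L,\alpha'/L)\to k^{-1}(e^{\alpha u},f_k)(e^{\alpha'u},f_k),$$
locally uniformly in complex $\alpha,\alpha'$. The left side is divisible by $\alpha^{k-1}$.

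Compare Taylor coefficients. For polynomials $f,g$, the function $\langle Y_f,P^0_{Lt}Y_g\rangle$ is a combination of the $e^{-kt}$ with $k\le\deg f+1$, and its coefficients tend to $k^{-1}(f,f_k)(g,f_k)$. The spectral theorem gives (i). Setting $t=0$ gives (iii) for polynomials. Differentiating at $t=0$ gives (ii), because $L\mathcal E^0(Y_f,Y_g)=\int fg\,d\mu_L$.

All exponents $i+j$ in (2.7) are at least $1$, so $\|Y_f\|^2\le\int f^2d\mu_L$ for general $f$. This extends (iii) by polynomial approximation. $\square$

By (ii) and (2.5), $\sigma(du)=\mathbb E_uc_0^+\,du$. We regard a quasilocal $F$ as a function on edges by evaluating $F_{x(e)}$ at the lower end of $e$. Then
$$\int\zeta(x/L)F\,d\mu_L\to\int\zeta F\,d\mu,\qquad \mu:=\sigma(du)\,\mu_u(d\eta). \tag{2.8}$$

## 3. A Bochner inequality

In §§3–4 we fix $u\in(-2,2)$. Expectations refer to $\mathbb S_u$, and constants may depend on $u$.

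Let $N\ge2$. A *fiber* is a class of configurations obtained from one another by exchanges at the bonds $|x|\le N$. Each fiber is a copy of the lattice of Young diagrams inside a rectangle, and we let $|\cdot|$ be its rank function. Let $\mathcal G$ be the $\sigma$-algebra of events that are unions of fibers. By (2.6), the conditional law on a fiber has the form $\Omega^2$, with $\Omega(\eta^x)/\Omega(\eta)=r_x$ on $\mathcal C_x^+$.

Let $\mathcal L_N$ be the generator on a fiber with rates $c_x^\pm$, $|x|\le N$. Define a function on its edges by
$$\theta=-\nabla\mathcal L_N|\cdot|=-\nabla\sum_{|y|\le N}(c_y^+-c_y^-).$$
For a function $g$ on edges, $g_x(\eta)$ denotes its value on the edge joining $\eta$ and $\eta^x$. Edges are always oriented upwards.

**Proposition 3.1.** *Let $h$ be a function on a fiber and $g=\nabla h$. Then*
$$\mathbb E\Bigl[\sum_xc_x^+\theta_xg_x^2+\sum_{x\ne y}\frac{c_x^+c_y^-}{(x-y)^2}(g_x-g_y)^2\Bigm|\mathcal G\Bigr]\le\mathbb E\bigl[(\mathcal L_Nh)^2\mid\mathcal G\bigr],$$
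*where $|x|,|y|\le N$.*

*Proof.* For an arbitrary function $g$ on edges put $\delta g=\sum_x(c_x^+-c_x^-)g_x$. Thus $\delta\nabla h=\mathcal L_Nh$.

Two boxes that can be added to the same configuration span a square with vertices $00,10,01,11$. Let $\operatorname{curl}g$ be the circulation of $g$ around it. Consider the quadratic form
$$Q(g)=\mathbb E[(\delta g)^2\mid\mathcal G]+\sum_{\text{squares}}\Omega_{10}\Omega_{01}(\operatorname{curl}g)^2 .$$
Its off-diagonal entries $Q_{ee'}$ are as follows.

- If $e,e'$ share their lower end or their upper end, they span a square. The two terms of $Q$ contribute $\pm\Omega_{10}\Omega_{01}$ and cancel.
- If $e,e'$ are opposite sides of a square, the entry is $-\Omega_{10}\Omega_{01}$.
- Suppose $e,e'$ form a path $\eta^y\nearrow\eta\nearrow\eta^x$. The first term contributes $-\Omega(\eta^y)\Omega(\eta^x)$. If $|x-y|\ge2$, the path lies in a square, which by (1.4) contributes $(1-(x-y)^{-2})\Omega(\eta^y)\Omega(\eta^x)$. If $|x-y|=1$, there is no square. In both cases the entry is $-\Omega(\eta)^2c_x^+c_y^-/(x-y)^2$.

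All other off-diagonal entries vanish.

Since $\operatorname{curl}1=0$ and $\delta1=\mathcal L_N|\cdot|$, summation by parts shows that the row sum at the edge $(\eta,\eta^x)$ is $\Omega(\eta)^2c_x^+\theta_x$. Now write
$$Q(g)=\sum_e\Bigl(\sum_{e'}Q_{ee'}\Bigr)g(e)^2-\sum_{\{e,e'\}}Q_{ee'}\bigl(g(e)-g(e')\bigr)^2 .$$
Discard the nonnegative contribution of opposite sides, and use $\operatorname{curl}\nabla h=0$. $\square$

**Lemma 3.2.** *There is $c>0$ such that the event $\mathcal A_N=\{\theta\ge c/N\text{ on the whole fiber}\}$ has probability tending to $1$.*

*Proof.* First work on $\mathbb Y$, with any translate of the window. Add a box at a bond $x$ of the window. By (1.3), the full sum $\sum_y(c_y^+-c_y^-)$ decreases. Each term with $y\ne x$ weakly increases. For $|y-x|\ge2$ this follows from (1.4). For $|y-x|=1$ we have $c_y^+=0$ before the move and $c_y^-=0$ after it.

Hence $\theta_x$ is at least the total increase of any set of terms outside the window. By (1.4),
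$$\theta_x\ge(4N)^{-2}\sum_{y=2N}^{3N}c_y^+\qquad\text{on }\mathcal C_x^+ .$$
This is an inequality between quasilocal functions, so it holds $\mathbb S_u$-almost surely.

By (0.2), each $c_y^+$ in this sum varies over a fiber by a factor bounded uniformly in $N$. By the ergodic theorem, $N^{-1}\sum_{y=2N}^{3N}c_y^+\to\mathbb Ec_0^+>0$ in probability. $\square$

**Corollary 3.3.** *Let $|F|\le2$ and $\mathbb E[F\mid\mathcal G]=0$, with $F=0$ outside $\mathcal A_N$. Solve $-\mathcal L_Nh=F$ on each fiber and put $g=\nabla h$. Then*
$$|g|\le CN,\qquad\mathbb E\sum_xc_x^-g_x^2\le CN,\qquad\mathbb E\sum_{x\ne y}\frac{c_x^+c_y^-}{(x-y)^2}(g_x-g_y)^2\le4. \tag{3.1}$$

*Proof.* The last two bounds follow from Proposition 3.1, since $\mathbb Ec_x^-g_x^2=\mathbb Ec_x^+g_x^2$.

For the first, Lemma 1.2 applies to $e^{t\mathcal L_N}$. On $\mathcal A_N$ the function $-\mathcal L_N|\cdot|-\frac cN|\cdot|$ is increasing, so
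$$\tfrac d{dt}\nabla e^{t\mathcal L_N}|\cdot|\le-\tfrac cN\,\nabla e^{t\mathcal L_N}|\cdot| .$$
Thus $|\nabla e^{t\mathcal L_N}F|\le4e^{-ct/N}$. Integrate over $t$. $\square$

## 4. Closed forms of the discrete sine process

### 4.1. Statement

A *form* is a measurable function $v$ on $\mathcal C_0^+$. Its translates $v_x$ are functions on $\mathcal C_x^+$. The form is *closed* if, for all $|x-y|\ge2$,
$$v_x(\eta)+v_y(\eta^x)=v_y(\eta)+v_x(\eta^y)\quad\text{a.s. on }\mathcal C_x^+\cap\mathcal C_y^+ . \tag{4.1}$$
Constants are closed. Put $\|F\|_{(x)}^2=\mathbb E\,c_x^+a_xF^2$.

**Theorem 4.1.** *Let $v$ be closed, with $\|v\|_{(0)}<\infty$ and $\int v\,d\mu_u=0$. Then $v$ is a limit, in the norm $\|\cdot\|_{(0)}$, of forms $\partial w$ with $w$ local.*

In this section constants may also depend on $v$. Two saturated chains of Young diagrams with the same ends differ by a sequence of moves across squares. So on almost every fiber there is a unique *potential* $\Psi_N$ with
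$$(\nabla\Psi_N)_x=v_x\quad(|x|\le N),\qquad\mathbb E[\Psi_N\mid\mathcal G]=0 .$$

### 4.2. Sublinearity of the potential

**Lemma 4.2.** *For each $p$ there is $C$ such that the following holds. For an interval $B$ of $b$ bonds, with probability at least $1-Cb^{-50}$,*
$$\sum_{x\in B}R_x^p\le Cb,\qquad\sum_{x\in B}c_x^-\ge b/C. \tag{4.2}$$

*Proof.* We may assume $p\ge1$. Since $q(d)=1/d+O(d^{-3})$, Hilbert's inequality shows that a signed sum of $j$ distinct variables $\log r_x$ equals $X_f$ with $\sum f^2\le Cj$. By Lemma 2.1(i), the $j$th largest of the $|\log r_x|$, $x\in B$, exceeds $t$ with probability at most $(2eb/j)^je^{-cjt^2}$.

Take $t_j^2=C_1(\log(2eb/j)+j^{-1}\log b)$ with $C_1$ large. Each of these probabilities is then at most $b^{-51}$. Since $pt_j\le t_j^2/(4C_1)+C$,
$$\sum_{j\le b}e^{pt_j}\le C\sum_{j\le b}(b/j)^{1/4}\,b^{1/(4j)}\le Cb.$$
This proves the first bound.

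By Hadamard's inequality for $K$ and $1-K$, each pattern on the sites adjacent to $B$ has probability at most $e^{-cb}$. For small $\varepsilon$, at most $Ce^{cb/2}$ patterns have fewer than $\varepsilon b$ bonds of type $\mathcal C^-$. When there are at least $\varepsilon b$ such bonds, Cauchy–Schwarz gives $\sum_Bc_x^-\ge(\varepsilon b)^2/\sum_BR_x$. $\square$

**Proposition 4.3.** *$\Psi_N/N\to0$ in probability.*

*Proof.* Apply Corollary 3.3 to $F=1_{\mathcal A_N}(\operatorname{sgn}\Psi_N-\mathbb E[\operatorname{sgn}\Psi_N\mid\mathcal G])$. Summation by parts on each fiber gives
$$\mathbb E\,1_{\mathcal A_N}|\Psi_N|=\mathbb E\sum_{|x|\le N}c_x^+v_xg_x. \tag{4.3}$$
By Lemma 3.2 it suffices to show that this is $o(N)$.

Split the window into blocks $B$ of lengths between $b$ and $2b$, where $b=\lfloor N^{1/4}\rfloor$. Choose $p$ with $R/a\le CR^p$. Let $\mathcal B$ be the event that all blocks satisfy (4.2). Then $\mathbb P(\mathcal B^c)\le CN^{-11}$.

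By the first bound in (3.1) and Hölder's inequality, $\mathcal B^c$ contributes at most $CN^2\,\mathbb P(\mathcal B^c)^{1/4}=o(1)$ to (4.3).

On $\mathcal B$ put
$$\bar g_B=\frac{\sum_Bc_y^-g_y}{\sum_Bc_y^-},\qquad \bar v_B=\frac1{|B|}\sum_Bc_x^+v_x,$$
and write $g_x=(g_x-\bar g_B)+\bar g_B$ for $x\in B$.

On $\mathcal B$ we have $1/a_x\le Cb$ and $\sum_Bc_y^-\ge b/C$. Jensen's inequality then gives
$$\sum_{x\in B}\frac{c_x^+}{a_x}(g_x-\bar g_B)^2\le Cb^2\sum_{x\ne y\in B}\frac{c_x^+c_y^-}{(x-y)^2}(g_x-g_y)^2 .$$
Also $\mathbb E\sum_xc_x^+a_xv_x^2\le CN$. By Cauchy–Schwarz and the third bound in (3.1), the terms $g_x-\bar g_B$ contribute at most $Cb\sqrt N=o(N)$.

For the remaining terms, $|B|\,\bar g_B^2\le C\sum_Bc_y^-g_y^2$ on $\mathcal B$. By the second bound in (3.1), they contribute at most
$$\mathbb E\,1_{\mathcal B}\sum_B|B|\,|\bar g_B\bar v_B|\le CN\max_B\|1_{\mathcal B}\bar v_B\|_2 .$$
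The variable $c_0^+v$ is integrable with mean zero, so $\bar v_B\to0$ in probability by the ergodic theorem. Moreover, by (4.2),
$$1_{\mathcal B}\,\bar v_B^2\le\frac C{|B|}\sum_Bc_x^+a_xv_x^2,$$
and these averages are uniformly integrable. Hence the maximum tends to $0$. $\square$

### 4.3. Localization

Let $\mathcal F_n$ be generated by the $\eta_y$ with $|y|<n$. For a bond $|x|<n$ put
$$d=n-|x|,\qquad\rho=\rho_{x,n}=r_x^2/\mathbb E[r_x^2\mid\mathcal F_n].$$

**Lemma 4.4.** *(i) $\|\rho-\mathbb E[\rho\mid\mathcal F_{n+j}]\|_p\le C_p/(d+j)$ for $j\ge0$. In particular, $\|\rho-1\|_p\le C_p/d$.*

*(ii) The operators $F\mapsto\mathbb E[\rho F\mid\mathcal F_n]$ are bounded in $\|\cdot\|_{(x)}$, uniformly in $x$ and $n$. Moreover, $\|\mathbb E[\rho v_x\mid\mathcal F_n]-v_x\|_{(x)}\to0$ as $d\to\infty$.*

*Proof.* (i) Write $\log r_x=X_f$. Let $\tilde f$ agree with $f$ at distances greater than $d$ from $x$, and interpolate linearly in between. Then $r_xe^{-X_{\tilde f}}$ is $\mathcal F_n$-measurable, and
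$$\sup|\tilde f|\le C/d,\qquad\sum\tilde f^2\le C/d,\qquad\sum_y(\tilde f(y+1)-\tilde f(y))^2\le C/d^3 .$$
The sine kernel is a projection with $|K(y,y')|\le|y-y'|^{-1}$, so
$$\|X_{\tilde f}\|_2^2=\tfrac12\sum_{y,y'}K(y,y')^2(\tilde f(y)-\tilde f(y'))^2\le C\sum_{k\ge1}k^{-2}\min(d^{-1},k^2d^{-3})\le Cd^{-2}.$$
Lemma 2.1(i),(iii) and Hölder's inequality give $\|r_x^2-\mathbb E[r_x^2\mid\mathcal F_n]\|_p\le C_p/d$. Apply this with $n+j$ in place of $n$. The claim follows because $1/\mathbb E[r_x^2\mid\mathcal F_n]\le\mathbb E[r_x^{-2}\mid\mathcal F_n]$ has bounded moments.

(ii) Put $V=r_xa_x$. By the conditional Cauchy–Schwarz inequality, boundedness follows from
$$\mathbb E[V\mid\mathcal F_n]\;\mathbb E[\rho^2/V\mid\mathcal F_n]\le C .$$
Let $Z=\log r_x-\mathbb E[\log r_x\mid\mathcal F_n]$. By Lemma 2.1(i),(ii), $Z$ is conditionally sub-Gaussian with an absolute constant. By Jensen's inequality, $\rho\le e^{2Z}$. By (0.1), $V$ is within a factor $Ce^{C|Z|}$ of a positive $\mathcal F_n$-measurable variable. This proves the displayed bound.

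The operator fixes the translate to $x$ of any given local function once $d$ is large. Local functions are dense, so the convergence follows. $\square$

*Proof of Theorem 4.1.* Fix $\varepsilon>0$, and let $T$ be $\Psi_{2N}$ truncated at the levels $\pm\varepsilon N$. On $\mathcal C_x^+$, for $|x|\le2N$,
$$|(\nabla T)_x-v_x|\le|v_x|\,1\{|\Psi_{2N}|+|v_x|>\varepsilon N\}.$$
The variables $c_x^+a_xv_x^2$ are integrable and identically distributed. So Proposition 4.3 gives
$$\max_{|x|\le2N}\|(\nabla T)_x-v_x\|_{(x)}\to0. \tag{4.4}$$

Put $T_n=\mathbb E[T\mid\mathcal F_n]$. For $N\le n<2N$ consider the local function $w_n=T_n/(2n-1)$. By translation invariance,
$$\|\partial w_n-v\|_{(0)}\le\frac1{2n-1}\sum_{|x|<n}\|(\nabla T_n)_x-v_x\|_{(x)}+C\varepsilon. \tag{4.5}$$
The last term accounts for the two bonds $x=\pm n$, where $|\nabla T_n|\le2\varepsilon N$.

For $|x|<n$, (2.6) gives $T_n(\eta^x)=\mathbb E[\rho\,T(\eta^x)\mid\mathcal F_n]$ on $\mathcal C_x^+$. Thus
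$$(\nabla T_n)_x=\mathbb E[\rho\,(\nabla T)_x\mid\mathcal F_n]+\Delta_{x,n},\qquad\Delta_{x,n}=\mathbb E[(\rho-1)T\mid\mathcal F_n].$$
By (4.4) and Lemma 4.4(ii), the differences between the first terms and the $v_x$ contribute $o(1)$ to (4.5), uniformly in $n$.

The terms $\Delta_{x,n}$ come from the long-range interaction. For any $j\ge1$,
$$\Delta_{x,n}=\mathbb E\bigl[(\rho-1)(T_{n+j}-T_n)+(\rho-\mathbb E[\rho\mid\mathcal F_{n+j}])\,T\bigm|\mathcal F_n\bigr].$$
Since $\|\cdot\|_{(x)}\le C\|\cdot\|_3$, Lemma 4.4(i) yields
$$\|\Delta_{x,n}\|_{(x)}\le\frac Cd\|T_{n+j}-T_n\|_6+\frac{C\varepsilon N}j .$$

Martingale increments are orthogonal, so $\sum_n\|T_{n+j}-T_n\|_2^2\le j(\varepsilon N)^2$. Also $|T_{n+j}-T_n|\le2\varepsilon N$. Therefore the average of $\|T_{n+j}-T_n\|_6$ over $N\le n<2N$ is at most $2\varepsilon N(j/N)^{1/6}$.

Take $j=\lceil\sqrt{dN}\rceil$. Averaged over $n$, the contribution of the $\Delta_{x,n}$ to (4.5) is at most
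$$C\varepsilon\sum_{d\le2N}\Bigl(d^{-1}(d/N)^{1/12}+(dN)^{-1/2}\Bigr)\le C\varepsilon .$$
So for large $N$ some $n$ satisfies $\|\partial w_n-v\|_{(0)}\le C\varepsilon$, with $C$ independent of $\varepsilon$. $\square$

## 5. Limit transition in the bulk

### 5.1. The function $\kappa$

Put $D=L\nabla$. Then $DY_f=f(x/L)$ and $L\mathcal E(h)=\int a(Dh)^2d\mu_L$.

For local $w$ and $\zeta\in C_c(-2,2)$, let $\chi_{\zeta,w}$ be $L^{-1}\sum_x\zeta(x/L)w_x$ minus its mean. By (2.5) and the uniform continuity of $\zeta$,
$$\|\chi_{\zeta,w}\|\to0,\qquad \sup_e|D\chi_{\zeta,w}-\zeta(x/L)\,\partial w|\to0. \tag{5.1}$$

By (1.3), $L\mathcal L^0Y_1=-Y_1$. Hence $\int D\chi_{\zeta,w}\,d\mu_L=\langle\chi_{\zeta,w},Y_1\rangle\to0$. It follows from (2.8) that $\int\partial w\,d\mu_u=0$ for all $u$. Cauchy–Schwarz in (0.3) now gives
$$\Bigl(\int a^{-1}d\mu_u\Bigr)^{-1}\le\kappa(u)\le\int a\,d\mu_u. \tag{5.2}$$
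By Proposition 2.2(i), both integrals are bounded uniformly in $u$. The function $\kappa$ is measurable, being an infimum of continuous functions.

*Comment.* Proposition 2.2(iii) and (5.2) show that $\kappa(u)\to a_+$ as $u\to2$. For the Metropolis rule $a_+=1$. On the other hand $\kappa(u)<1$ for every $u$, because $r_0$ is not constant, by (1.4). So $\kappa$ is not constant in this case.

The operator $\kappa^{-1}\Lambda^{-1}$ is compact, positive and injective on $L^2(\kappa\sigma)$. Hence there is a complete system $\psi_1,\psi_2,\dots$ in $L^2(\sigma)$ with
$$\kappa\psi_j=\omega_j\Lambda^{-1}\psi_j,\qquad\omega_j>0,\qquad(\psi_i,\Lambda^{-1}\psi_j)=\delta_{ij}.$$
The covariance in Theorem A equals $\sum_je^{-\omega_j|t-s|}(f,\Lambda^{-1}\psi_j)(g,\Lambda^{-1}\psi_j)$.

For a general $f\in L^2(\sigma)$, let $Y_f$ mean $Y_{p_L}$, where the polynomials $p_L$ tend to $f$ sufficiently slowly. Corollary 2.4(iii) then holds for all $f,g\in L^2(\sigma)$.

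### 5.2. The resolvent

Fix $\psi=\psi_j$ and $\omega=\omega_j$. Put $g=(1+\omega)\psi$ and $h=(1-L\mathcal L)^{-1}Y_g$.

**Proposition 5.1.** *We have $\|h-Y_\psi\|\to0$. For every $\varepsilon>0$ there is a finite sum $U=Y_f+\sum_i\chi_{\zeta_i,w_i}$, with $f\in C_c(-2,2)$, $\zeta_i$ and $w_i$ independent of $L$, such that*
$$\limsup_{L\to\infty}L\mathcal E(h-U)\le\varepsilon .$$

*Proof.* The function $h$ minimizes
$$\Phi_L(U)=\|U\|^2+L\mathcal E(U)-2\langle U,Y_g\rangle,$$
and $\psi$ minimizes
$$\Phi(f)=(f,\Lambda^{-1}f)+(\kappa f,f)-2(f,\Lambda^{-1}g).$$
We compare the two minima.

*Lower bound.* Choose finitely supported $U_L$ with $\Phi_L(U_L)\le\min\Phi_L+o(1)$. Then $\|U_L\|$ and $L\mathcal E(U_L)$ are bounded. Pass to a subsequence realizing $\liminf\min\Phi_L$.

Let $F$ be a finite sum of products of a function in $C_c(-2,2)$ and a quasilocal function. Then
$$\Bigl|\int DU_L\,F\,d\mu_L\Bigr|^2\le L\mathcal E(U_L)\int F^2a^{-1}d\mu_L,$$
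and the last integral converges by (2.8). Such $F$ are dense in $L^2(a^{-1}\mu)$. So, along a further subsequence, there is $v\in L^2(a\mu)$ with
$$\int DU_L\,F\,d\mu_L\to\int vF\,d\mu,\qquad\int av^2d\mu\le\liminf L\mathcal E(U_L). \tag{5.3}$$

We claim that $v(u,\cdot)$ is closed for almost every $u$. The function $DU_L$ satisfies (4.1) exactly at each pair of bonds $x,x+y$ with $|y|\ge2$. Multiply this identity by $L^{-1}\zeta(x/L)w_x$, with $w$ local and supported on $\mathcal C_0^+\cap\mathcal C_y^+$. Sum over $x$ and take the expectation.

After a shift, and a change of variables by detailed balance where needed, each of the four terms has the form $\int DU_L\,F\,d\mu_L+o(1)$ with $F$ as above. Pass to the limit by (5.3), and undo the changes of variables by (2.6). This gives (4.1) for $v$, tested against $\zeta w$. Countably many such tests prove the claim.

Let $\bar v(u)=\int v\,d\mu_u$. This function lies in $L^2(\sigma)$. Theorem 4.1, applied to $v(u,\cdot)-\bar v(u)$, gives
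$$\int av^2d\mu\ge(\kappa\bar v,\bar v). \tag{5.4}$$

By (2.4) and Corollary 2.4(ii), the first relation in (5.3) also holds when $F$ is a polynomial $p(x/L)$. By Corollary 2.4(i),
$$(\bar v,p)=\lim\int DU_L\,DY_p\,d\mu_L=\lim\langle U_L,Y_{\Lambda p}\rangle .$$
Hence $\langle U_L,Y_f\rangle\to(\bar v,\Lambda^{-1}f)$ for all $f\in L^2(\sigma)$. Taking $f=\bar v$ gives $\liminf\|U_L\|^2\ge(\bar v,\Lambda^{-1}\bar v)$. Together with (5.3) and (5.4), this shows
$$\liminf\min\Phi_L\ge\Phi(\bar v)\ge\Phi(\psi).$$

*Upper bound.* Approximate $\psi$ by $f\in C_c(-2,2)$. The infimum in (0.3) may be taken over a countable set of local functions. So there are finitely many disjoint Borel sets $B_i$, covering all of $(-2,2)$ except a set of small measure, and local functions $w_i$ that are almost optimal on $B_i$.

Approximate $f1_{B_i}$ in $L^2(\sigma)$ by $\zeta_i\in C_c(-2,2)$, and form $U$. By (5.1) and (2.8),
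$$L\mathcal E(U)\to\int a\Bigl(f+\sum_i\zeta_i\,\partial w_i\Bigr)^2d\mu .$$
This limit exceeds $(\kappa\psi,\psi)$ by as little as we wish. So we can arrange that $\limsup\Phi_L(U)\le\Phi(\psi)+\varepsilon$ and $\limsup\|U-Y_\psi\|\le\varepsilon$.

Both assertions now follow from the identity
$$\|h-U\|^2+L\mathcal E(h-U)=\Phi_L(U)-\min\Phi_L.\qquad\square$$

### 5.3. Proof of Theorem A

Let $h_j$ be the function $h$ corresponding to $\psi_j$, and put $Z_j(t)=h_j(\lambda(Lt))$. Proposition 5.1 gives $\|L\mathcal Lh_j+\omega_jh_j\|\to0$. Thus
$$dZ_j=-\omega_jZ_j\,dt+\epsilon_j(t)\,dt+dN_j, \tag{5.5}$$
where $\epsilon_j$ is stationary with $\mathbb E\epsilon_j^2\to0$, and $N_j$ is a square integrable martingale.

The predictable bracket of $N_i$ and $N_j$ has density $\Gamma(h_i,h_j)(\lambda(Lt))$, where
$$\Gamma(h,h')=\frac1L\sum_x(c_x^++c_x^-)\,a_x\,(Dh)_x(Dh')_x,\qquad \mathbb E|\Gamma(h,h')|\le2L\sqrt{\mathcal E(h)\mathcal E(h')}.$$
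For functions $U,U'$ of the form in Proposition 5.1, $\Gamma(U,U')$ converges in $L^1$ to a constant, by (5.1) and (2.5). By that proposition the same holds for $\Gamma(h_i,h_j)$. The constant is
$$\lim2L\mathcal E(h_i,h_j)=-2\lim\langle h_i,L\mathcal Lh_j\rangle=2\omega_j\delta_{ij}.$$

The functions $DU$ are uniformly bounded and approximate $Dh_j$ in $L^2(a\mu_L)$. Hence, for every $\varepsilon>0$,
$$\int a(Dh_j)^2\,1\{|Dh_j|>\varepsilon L\}\,d\mu_L\to0 .$$
This is the Lindeberg condition for the jumps of $N_j$. By the martingale central limit theorem, the $N_j$ converge jointly to independent Brownian motions with variances $2\omega_jt$.

Solve (5.5) starting from time $-T$. The initial condition contributes $O(e^{-\omega_j(t+T)})$ in $L^2$. Let $L\to\infty$ and then $T\to\infty$. The $Z_j$ converge in finite-dimensional distributions to independent stationary Ornstein–Uhlenbeck processes with covariances $e^{-\omega_j|t-s|}$.

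Finally, $\|h_j-Y_{\psi_j}\|\to0$, and finite combinations of the $\psi_j$ are dense in $L^2(\sigma)$. Corollary 2.4(iii) and stationarity extend the convergence to all $Y_f$. $\square$

## 6. Limit transition at the edge

We show that the energy of an edge observable stays near the edge under the solvable dynamics. Let
$$G=L^{-1/3}\sum_{\square\in\lambda}\exp\bigl(L^{-1/3}(c(\square)-2L)\bigr),$$
so that $\nabla G=L^{-1/3}e^{\tilde x}$. By Lemma 1.2, the following measure on $\mathbb R$ is nonnegative:
$$\nu_t=L^{1/3}\sum_em(e)\,\nabla P^0_{L^{2/3}t}G(e)\;\delta_{\tilde x(e)} .$$

**Lemma 6.1.** *For $1\le H\le L^{2/3}$, we have $\nu_t(|\tilde x|\ge H)\le C(1+t)H^{-1/2}$.*

*Proof.* Put $\hat\nu_t(\varepsilon)=\int e^{\varepsilon\tilde x}d\nu_t$. By (2.4), $\hat\nu_0$ is bounded on $[-\frac12,3]$. By Proposition 2.3, for $\varepsilon\ge0$,
$$\hat\nu_t(\varepsilon)=\hat\nu_0(\varepsilon)\sum_{k\ge1}\pi_k\,e^{-ktL^{-1/3}},$$
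where $\pi$ is the probability distribution proportional to $k\gamma_k(\varepsilon L^{-1/3},L^{-1/3})$. In particular, $\hat\nu_t(\varepsilon)\le\hat\nu_0(\varepsilon)$.

Now take $\varepsilon=1/H$. Then $\pi_k$ is proportional to $k\,I_k(X)I_k(X')\sinh(\alpha k)$, where
$$X=2L\varsigma(\varepsilon L^{-1/3})\asymp\varepsilon L^{2/3},\qquad X'=2L\varsigma(L^{-1/3}),\qquad\alpha\le L^{-1/3}.$$
The factor $I_k(X')$ decreases in $k$, so removing it can only increase the mean of $\pi$.

Let $Z$ have the law $e^{-X}I_k(X)$ on $\mathbb Z$. This is a continuous time simple random walk at time $X\ge1$. So $\mathbb EZ^2=X$, and $Z/\sqrt X$ has uniformly bounded exponential moments. Since $\alpha\sqrt X\le C$,
$$\sum_kk\pi_k\le\frac{\mathbb E|Z|^3\cosh\alpha Z}{\mathbb EZ^2}\le C\sqrt X\le C\sqrt\varepsilon\,L^{1/3}.$$
Therefore $\hat\nu_0(\varepsilon)-\hat\nu_t(\varepsilon)\le Ct\sqrt\varepsilon$. Expanding the square,
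$$\int(1-e^{\varepsilon\tilde x})^2d\nu_t\le\int(1-e^{\varepsilon\tilde x})^2d\nu_0+Ct\sqrt\varepsilon\le C\varepsilon^2+Ct\sqrt\varepsilon .$$
The integrand is at least $(1-e^{-1})^2$ on $\{|\tilde x|\ge H\}$. $\square$

*Proof of Theorem B.* By rescaling time we may assume $a_+=1$.

For the solvable process, the correlation functions converge to those of the extended Airy kernel by [BO2, Theorem 4.4]; see also [PS]. The usual passage to individual rows applies. Indeed, (2.2) gives $\mathbb E\eta_y\le CL^{-1/3}e^{-\tilde y}$, which controls the right tail. Together with $|J_k|\le CL^{-1/3}$, it also bounds the rescaled kernel on compact sets, for any fixed collection of times.

It remains to show that (1.1) tends to $0$ when the time increments are $O(L^{2/3})$. We may take each $F_j$ to be a fixed compactly supported Lipschitz function of finitely many rescaled rows. Then
$$|\nabla F_j|\le CL^{-1/3},\qquad|\nabla F_j|\le C\,\nabla G .$$

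By (1.3), $\nabla P_s^0|\cdot|\le1$. Apply Lemma 1.2 repeatedly, with the comparison functions $|\cdot|$ and $G$. For $s=O(L^{2/3})$, the function $v=L^{1/3}\nabla P^0_sg_j$ is uniformly bounded. Moreover, $|v|$ is at most a finite sum of terms $CL^{1/3}\nabla P^0_{s'}G$ with $s'=O(L^{2/3})$. By Lemma 6.1,
$$\sum_{|\tilde x|\ge H}m|v|\le CH^{-1/2},\qquad1\le H\le L^{2/3}.$$

By Lemma 1.1, we must show that $\sum m\hat av^2\to0$ uniformly in $s$. Let $B$ be the set of edges with $H\le|\tilde x|<2H$. By (2.4), $\sum_Bm\hat a^8\le CH^{3/2}$. If $L^{2/3}/2<H\le L^{2/3}$, the same bound holds for $B=\{|\tilde x|\ge H\}$, by the first part of (2.4). In either case Hölder's inequality gives
$$\sum_Bm\hat av^2\le C\Bigl(\sum_Bm|v|\Bigr)^{7/8}\Bigl(\sum_Bm\hat a^8\Bigr)^{1/8}\le CH^{-1/4}.$$
Summing over dyadic scales, the edges with $|\tilde x|\ge H$ contribute $O(H^{-1/4})$.

The other edges contribute at most
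$$C\sum_{|\tilde x|<H}\mathbb P(\mathcal C_x^+)\;\mathbb E[r_x\hat a_x\mid\mathcal C_x^+].$$
For fixed $H$, the sum of the probabilities is bounded by (2.3). The conditional expectations tend to $0$ uniformly, by Proposition 2.2(i),(iii). Let $L\to\infty$ and then $H\to\infty$. $\square$

## 7. Limit transition to the Whittaker kernel

Now let
$$M(\lambda)=(1-\xi)^{zz'}\xi^{|\lambda|}\prod_{\square\in\lambda}(z+c(\square))(z'+c(\square))\left(\frac{\dim\lambda}{|\lambda|!}\right)^2 .$$
Substituting the transition and cotransition probabilities shows that the stationary process of [BO1] is the case $a\equiv1$ of §1.1, with
$$m(\lambda,\nu)=\frac{\sqrt{\xi(z+x)(z'+x)}}{1-\xi}\,\sqrt{M(\lambda)M(\nu)} .$$
Its total rates of adding and removing a box are $\xi(zz'+|\lambda|)/(1-\xi)$ and $|\lambda|/(1-\xi)$. Hence $\nabla P_t^0|\cdot|=e^{-t}$, and
$$\sum_em=\frac{\bar n}{1-\xi},\qquad\bar n=\mathbb E|\lambda|=\frac{zz'\xi}{1-\xi}.$$
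Relation (1.4) still holds, and so does Lemma 1.2. Let $\mu_\xi$ be $m$ normalized to a probability measure.

**Lemma 7.1.** *$\int(r+r^{-1}-2)\,d\mu_\xi=O(\sqrt{1-\xi})$ as $\xi\to1$.*

*Proof.* Call a bond $x$ a *corner* if $\eta_{x-1/2}\ne\eta_{x+1/2}$. Since $(r+r^{-1})\sqrt{M(\lambda)M(\nu)}=M(\lambda)+M(\nu)$,
$$\int(r+r^{-1})\,d\mu_\xi=\frac1{\bar n}\,\mathbb E\sum_{\text{corners}}\sqrt{\xi(z+x)(z'+x)}\le\frac1{\bar n}\,\mathbb E\sum_{\text{corners}}(|x|+C).$$

Consider the positive sites carrying particles and the negative sites carrying holes. The sum of $|y|$ over these sites is $|\lambda|$. Every corner $x\ne0$ is adjacent to one of them, and the two bonds adjacent to a site $y$ have absolute values summing to $2|y|$. Thus $\sum_{\text{corners}}|x|\le2|\lambda|$.

There are at most $2\sqrt{2|\lambda|}+1$ corners. So the integral is at most $2+O(\bar n^{-1/2})$. $\square$

*Proof of Theorem C.* The bound just proved shows that $\sum ma<\infty$. For each $\varepsilon>0$, the assumptions on $A$ give $\hat a\le\varepsilon+C_\varepsilon(r+r^{-1}-2)$. Hence $\int\hat a\,d\mu_\xi\to0$.

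Let the $F_j$ be bounded Lipschitz functions of finitely many rescaled rows and columns. Then $|\nabla F_j|\le C(1-\xi)$. By Lemma 1.2, a bound of the same form holds for $\nabla P_s^0g_j$. Lemma 1.1 gives
$$\|(P_t-P_t^0)g_j\|^2\le Ct\,(1-\xi)\,\bar n\int\hat a\,d\mu_\xi\to0 .$$
By (1.1), the two processes have the same limiting finite-dimensional distributions. For $A\equiv1$ the limit exists and is described by the extended Whittaker kernel, by [BO1, Theorem B] and [BO3]. $\square$
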